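\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,amscd}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{The homotopy type of the tangent cone in a $\mu$-constant family}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the projectivized tangent cones in a $\mu$-constant family of isolated
hypersurface singularities all have the same homotopy type. This settles the homotopy form
of Zariski's Question B for such families. The homeomorphism form is false by examples of
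Fern\'andez de Bobadilla. We also show that the Milnor fibres of the initial forms become
homotopy equivalent after one suspension, and that they are diffeomorphic if the tangent cones
are normal. For families, this gives part of a conjecture of Budur, Fern\'andez de Bobadilla,
L\^e and Nguyen. The proof uses Morse theory for sheaves on a finite dimensional space of loops.
\end{abstract}

\maketitle

\section*{Introduction}

The purpose of this paper is to prove the following invariance property of the
{\em tangent cone}:

\begin{thm} \label{thm:main}
Let $f_{t}:(\C^{n},0)\to(\C,0)$, with $n\geq 2$ and $t$ in a disc around $0$, be a holomorphic
family of germs with an isolated critical point, whose Milnor number does not depend on $t$.
Then for all sufficiently small $t$ the germ $f_{t}$ has the same multiplicity $\nu$ as $f_{0}$,
and the following holds.
\begin{enumerate}
\item[(a)] The projectivized tangent cones $X_{t}$ and $X_{0}$ are homotopy equivalent.
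The specialization map $sp:X_{t}\to X_{0}$ induces an isomorphism of integral cohomology rings,
and for $n\neq 3$ it is itself a homotopy equivalence.
\item[(b)] The embedding $j_{t}:F_{0}\cap\Omega\to F_{t}$ induces an isomorphism
\[H_{*}(F_{0},\Z)\simeq H_{*}(F_{0}\cap\Omega,\Z)\;\xrightarrow{\ \sim\ }\;H_{*}(F_{t},\Z)\:.\]
\end{enumerate}
\end{thm}

The notation is as follows:
\begin{enumerate}
\item $P_{t}$ is the {\em initial form} of $f_{t}$, i.e. its homogeneous part of degree $\nu$.
It defines the hypersurface $X_{t}:=\{P_{t}=0\}\subset\PP^{n-1}$ and the {\em Milnor fibre}
$F_{t}:=\{P_{t}=1\}\subset\C^{n}$.
\item $\Omega:=\{z\in\C^{n}\mid |P_{0}(z)|>c\,|z|^{\nu}\}$ is an open cone, and
$T:=\PP^{n-1}\setminus\PP(\Omega)$. We fix $c>0$ so small that $X_{0}\subset T$ is a homotopy
equivalence (\cite{Du}), and that $|z|$ has no critical value $\geq c^{-1/\nu}$ on $F_{0}$. Then
$F_{0}\cap\Omega=F_{0}\cap\{|z|<c^{-1/\nu}\}$ is diffeomorphic to $F_{0}$, and its inclusion into
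$F_{0}$ is a homotopy equivalence.
\item For small $t$ one has $|P_{t}(z)-P_{0}(z)|\leq c\,|z|^{\nu}/2$. Hence $X_{t}\subset T$, and
$sp$ is the composition of this inclusion with a homotopy inverse of $X_{0}\subset T$.
\item For the same $t$, the map $j_{t}(z):=(P_{0}(z)/P_{t}(z))^{1/\nu}\cdot z$ (with the principal
root) is an isomorphism $F_{0}\cap\Omega\simeq F_{t}\cap\Omega$. It commutes with the action of the
$\nu$-th roots of unity, i.e. with the {\em monodromy}.
\end{enumerate}

Zariski asked in \cite{Za} whether the embedded topological type of a hypersurface singularity
determines its multiplicity (Question A) and the topology of its projectivized tangent cone
(Question B). For $\mu$-constant families, Question A was answered positively by
Fern\'andez de Bobadilla and Pe\l ka \cite{FP}. So the equimultiplicity in theorem~\ref{thm:main}
is their theorem. We do not use it, since it comes out of our proof.

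Question B has a negative answer if one asks for a {\em homeomorphism}, even in such families
(\cite{FdB}). The following variant of the example of Brian\c{c}on and Speder \cite{BS} also
shows this. The polynomials
\[f_{t}=x_{1}^{15}+x_{1}x_{2}^{7}+x_{3}^{10}+x_{4}^{10}+t\,x_{2}^{6}(x_{3}^{2}+x_{4}^{2})\]
are weighted homogeneous with weights $(\frac{1}{15},\frac{2}{15},\frac{1}{10},\frac{1}{10})$.
For small $t$ their critical point is isolated, so the Milnor number is constant. Here
\[P_{t}=x_{2}^{6}\,\bigl(x_{1}x_{2}+t(x_{3}^{2}+x_{4}^{2})\bigr)\:.\]
Thus $X_{0}$ is a union of two planes, whereas $X_{t}$ is for $t\neq0$ the union of a smooth quadric
and a tangent plane. The points at which these spaces are not topological manifolds form one line
in the first case and two lines in the second. Therefore ``homotopy equivalent'' cannot be replaced
by ``homeomorphic'' in theorem~\ref{thm:main}(a).

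The local statement implies a global one:

\begin{cor} \label{cor:global}
Let $f_{t}$, $t\in[0,1]$, be germs with an isolated critical point and constant Milnor number, whose
Taylor coefficients depend continuously on $t$. Then the homotopy type of $X_{t}$ does not depend on
$t$. In particular, the number of irreducible components of the tangent cone is constant.
\end{cor}

Budur, Fern\'andez de Bobadilla, L\^e and Nguyen conjectured in \cite{BFLN} that the initial forms
of topologically equivalent germs have {\em homotopy equivalent Milnor fibres} (see \cite{Sa} for a
recent account). For families we obtain:

\begin{cor} \label{cor:milnor}
In the situation of theorem~\ref{thm:main}, the suspensions of $F_{t}$ and $F_{0}$ are homotopy
equivalent for small $t$. Suppose in addition that the tangent cone of $f_{0}$ is reduced and normal,
i.e. that the critical locus of $P_{0}$ has codimension $\geq3$ in $\C^{n}$. Then $F_{t}$ is
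diffeomorphic to $F_{0}$.
\end{cor}

\begin{rem}
Corollary~\ref{cor:milnor} falls short of the full conjecture of \cite{BFLN} for families. Without the
normality assumption the Milnor fibres need not be simply connected, and we cannot remove the
suspension. We also say nothing about topologically equivalent germs which are not joined by a
$\mu$-constant family.
\end{rem}

Two earlier results are closest to ours. By A'Campo's formula \cite{AC}, the Euler characteristic of
$X_{t}$ is constant as soon as the multiplicity is. And by \cite[rem.8.2]{FP} (compare \cite{Sa}),
the Borel--Moore homology groups of $F_{t}$ and $F_{0}$ are isomorphic, because both compute a Floer
homology group of the $\nu$-th iterate of the monodromy. Isomorphic homology groups do not determine
a homotopy type. What we add is that the isomorphism is induced by a {\em map}, and that this map is
equivariant. This allows us to pass to $X_{t}$, and to apply the theorems of Whitehead and Smale.

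The idea of detecting the multiplicity by closed loops is due to McLean \cite{McL}. Its relation to
spaces of arcs comes from \cite{BFLN}, and its use in families from \cite{FP}. We follow this idea,
but need neither Floer homology nor resolution of singularities. We restrict the action functional of
the Hamiltonian $\lambda\re(e^{-im\theta}f)$ on $\C^{n}$ to trigonometric polynomials, in the spirit
of Conley and Zehnder \cite{CZ}, and apply the {\em micro-local Morse theory} of Kashiwara and
Schapira \cite{KS}.

The main point is an estimate for approximate critical loops. We write $s=e^{i\theta}$ and
$D=-i\,d/d\theta$. We denote the mean value over the circle by $\oint$, and the corresponding
$L^{2}$-norm by $\|\cdot\|$. The gradient is defined by $df_{x}(y)=\langle y,\nabla f(x)\rangle$,
with $\langle y,y'\rangle=\sum y_{i}\overline{y'_{i}}$.

\begin{thm} \label{thm:loops}
Let $f:(\C^{n},0)\to(\C,0)$ have an isolated critical point and multiplicity $\geq m\geq2$. Assume
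$|f|=O(|\nabla f|^{1+\kappa})$ near $0$, with $0<\kappa<1$, and put
\begin{equation} \label{eq:a}
B:=m+2/\kappa\:,\qquad a:=1/(B+1)\:.
\end{equation}
Then there are $\epsilon,r,C>0$ with the following property. Let $\lambda>0$, let
$\gamma:S^{1}\to\C^{n}$ be a smooth loop with $\sup|\gamma|\leq r$, and put
$w:=\lambda s^{m}\nabla f(\gamma)$. If $w\neq0$, then
\[\|(D-a)\gamma-w\|\leq\epsilon\,\|w\|\quad\Longrightarrow\quad\lambda\,\|w\|^{m-2}\leq C\:.\]
\end{thm}

So these loops only occur at the scale at which $f$ is governed by its homogeneous part of degree $m$.


\section{Morse theory on loops}

In this section we prove theorem~\ref{thm:loops}, and use it to calculate the local Morse cohomology
of the action functional. We fix $f,m,\kappa,B$ and $a$ as in that theorem. Let $P$ be the homogeneous
part of degree $m$ of $f$, which may be zero. The letter $C$ denotes constants which may change from
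line to line.

Choose a smooth non-decreasing function $b:\R\to\R$, with $b(y)=y$ for $y\leq B$ and $b(y)=B+1$ for
$y\geq B+2$. For small $x\neq0$ put
\[\beta(x):=b\Bigl(\frac{\log|f(x)|}{\log|x|}\Bigr)\:,\qquad
\xi(x):=\frac{\langle x,\nabla f(x)\rangle}{|x|\,|\nabla f(x)|}\:,\qquad
\zeta(x):=\frac{f(x)}{|x|\,|\nabla f(x)|}\:,\]
with $\beta(x):=B+1$ if $f(x)=0$. Then $\beta$ is smooth and $|\xi|\leq1$. Since $|f|\leq C|x|^{m}$,
one has $\beta\geq m-o(1)$ for $x\to0$. The next lemma is a substitute for Euler's identity. It is a
variant of the theory of characteristic exponents in \cite{KMP}.

\begin{lem} \label{lem:euler}
For $x\to0$ one has:
\begin{enumerate}
\item $\langle x,\nabla f\rangle=\beta f+o(|x|\,|\nabla f|)$.
\item $|f|\,|d\beta|=o(|\nabla f|)$.
\item Let $x_{j}\to0$ be a sequence such that $|\zeta(x_{j})|$ is bounded away from $0$ and
$\xi(x_{j})/\zeta(x_{j})\to m$. Then $|f(x_{j})|/|x_{j}|^{m}$ is bounded away from $0$.
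\end{enumerate}
\end{lem}

\begin{proof}
Consider first a non-constant real analytic arc $x(\tau)$ with $x(0)=0$, of order $p$. Then
$\tau x'=p\,x+O(\tau|x|)$, so that
\[p\,\langle x,\nabla f\rangle=\tau\,(f\circ x)'+O(\tau\,|x|\,|\nabla f|)\:.\]
If $f\circ x\equiv0$, then $\zeta=0$ and $\xi\to0$ along the arc. Otherwise $f\circ x$ has order
$e\,p$ for some $e\geq m$, and
\begin{equation} \label{eq:arc}
\xi-e\,\zeta\to0\quad\text{along the arc.}
\end{equation}
In both cases $\limsup|\zeta|\leq1/2$. So the curve selection lemma gives $|\zeta|\leq1$ near $0$.
At the points with $d\beta\neq0$ the quotient $\log|f|/\log|x|$ is bounded, and therefore
\[|f|\,|d\beta|\leq C\,\frac{|\nabla f|+|f|/|x|}{|\log|x||}\leq\frac{2C\,|\nabla f|}{|\log|x||}\:.\]
This proves (2).

For (1) we have to show $\xi-\beta\zeta\to0$. It suffices to consider a sequence $x_{j}\to0$ along
which $\xi$, $\zeta$ and $\log|f|/\log|x|$ have limits $\xi_{0}$, $\zeta_{0}$ and $e_{0}\in[m,\infty]$.
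The graph of $(\xi,\zeta)$ is a bounded subanalytic set. So by curve selection the limits
$(\xi_{0},\zeta_{0})$ are also attained along an analytic arc, which can be chosen in any subanalytic
set containing the $x_{j}$.

If $e_{0}>B$, then $|f|\leq|x|^{B}$ at $x_{j}$ for large $j$. Hence
$|f|/|\nabla f|\leq C|f|^{\kappa/(1+\kappa)}=o(|x|)$, because $B\kappa>1+\kappa$. So $\zeta_{0}=0$, and
the calculation for arcs gives $\xi_{0}=0$.

If $e_{0}\leq B$, then $\beta(x_{j})\to e_{0}$. Take rational numbers $e_{1}<e_{0}<e_{2}$, and an arc in
$\{|x|^{e_{2}}\leq|f|\leq|x|^{e_{1}}\}$. By (\ref{eq:arc}) one has $\xi_{0}=e\,\zeta_{0}$ for some
$e\in[e_{1},e_{2}]$. Letting $e_{1},e_{2}\to e_{0}$ we get $\xi_{0}=e_{0}\zeta_{0}$. This proves (1).

Finally, if (3) fails, then curve selection gives an arc along which $(\xi,\zeta,|f|/|x|^{m})$ tends to
$(m\zeta_{0},\zeta_{0},0)$, with $\zeta_{0}\neq0$. The last limit means $e>m$, whereas (\ref{eq:arc})
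gives $e=m$.
\end{proof}

To a small loop $\gamma$ and a number $\lambda>0$ we associate
\[g:=\lambda s^{-m}f(\gamma)\quad\text{and}\quad w:=\lambda s^{m}\nabla f(\gamma)\:.\]
Then $\langle y,w\rangle=\lambda s^{-m}df_{\gamma}(y)$, and the chain rule reads
\begin{equation} \label{eq:chain}
Dg+m\,g=\langle D\gamma,w\rangle\:.
\end{equation}
Fourier coefficients are denoted by a lower index, e.g. $w=\sum w_{k}s^{k}$. Note that $D$ multiplies
$s^{k}$ by $k$.

\begin{proof}[Proof of theorem~\ref{thm:loops}]
1.) Suppose the theorem is false. Then there is a sequence of pairs $(\lambda,\gamma)$ with $w\neq0$ and
\[\sup|\gamma|\to0\:,\qquad\|(D-a)\gamma-w\|=o(\|w\|)\:,\qquad\lambda\|w\|^{m-2}\to\infty\:.\]
Since $1+|k|\leq C|k-a|$ for all $k\in\Z$, we have $\|\gamma\|+\|D\gamma\|=O(\|w\|)$ and
\begin{equation} \label{eq:fourier}
\oint\langle\gamma,w\rangle=\sum_{k}\frac{|w_{k}|^{2}}{k-a}+o(\|w\|^{2})\:.
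\end{equation}

2.) We calculate the same integral in a second way. Put $\beta(0):=m$. By lemma~\ref{lem:euler}(1) we
have, uniformly on the loop,
\begin{equation} \label{eq:euler}
\langle\gamma,w\rangle=\beta g+o(|\gamma|\,|w|)\:.
\end{equation}
So (\ref{eq:chain}) gives
\begin{equation} \label{eq:ode}
Dg+(m-a\beta)\,g=|w|^{2}+R\:,\qquad\text{with}\quad\oint|R|=o(\|w\|^{2})\:.
\end{equation}
The function $h:=\beta/(m-a\beta)$ is bounded, because $a\beta\leq1<m$. By lemma~\ref{lem:euler}(2),
the product $hf$ is of class $C^{1}$, also at the origin, and $d(hf)=h\,df+o(|\nabla f|)$. From
$\oint D(hg)=0$ we therefore get
\[\oint h\,Dg=o(\|D\gamma\|\,\|w\|)=o(\|w\|^{2})\:.\]
Multiply (\ref{eq:ode}) by $h$, integrate and use (\ref{eq:euler}). This yields
\begin{equation} \label{eq:second}
\oint\langle\gamma,w\rangle=\oint h\,|w|^{2}+o(\|w\|^{2})\:.
\end{equation}

3.) Comparing (\ref{eq:fourier}) and (\ref{eq:second}) we find
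\[\sum_{k\neq1}\Bigl(\frac{1}{1-a}-\frac{1}{k-a}\Bigr)|w_{k}|^{2}
+\oint\frac{m\,(\beta-m)}{(1-a)(m-a\beta)}\,|w|^{2}=o(\|w\|^{2})\:.\]
The coefficients in the sum are bounded below by a positive number, and $\beta\geq m-o(1)$. Hence
\[\|w-w_{1}s\|=o(\|w\|)\quad\text{and}\quad\oint|\beta-m|\,|w|^{2}=o(\|w\|^{2})\:.\]
It follows that $\|(1-a)\gamma-w_{1}s\|=o(\|w\|)$ as well. So on each loop we can choose a point
$x=\gamma(\theta)$ such that
\[(1-a)|x|=(1+o(1))\,\|w\|\:,\qquad w(\theta)=(1-a)\,x+o(|x|)\:,\qquad\beta(x)\to m\:.\]
At this point $\langle\gamma,w\rangle=(1-a+o(1))|x|^{2}$, and (\ref{eq:euler}) gives
$m\,g=(1-a+o(1))|x|^{2}$. Therefore
\[|\zeta(x)|=\frac{|g|}{|\gamma|\,|w|}\to\frac{1}{m}\quad\text{and}\quad
\frac{\xi(x)}{\zeta(x)}=\frac{\langle\gamma,w\rangle}{g}\to m\:.\]
By lemma~\ref{lem:euler}(3) we get $\lambda|x|^{m}\leq C\lambda|f(x)|=C|g|\leq C|x|^{2}$. So
$\lambda\|w\|^{m-2}$ is bounded, which is a contradiction.
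\end{proof}

Next we define local Morse cohomology. For a locally closed subset $S$ of a manifold, $\Z_{S}$ denotes
the constant sheaf on $S$ extended by zero. All cohomology groups have integer coefficients. The sets
in the following definition are similar to the lenses of \cite{GV}.

\begin{defi}
Let $E$ be a finite dimensional real vector space, and $\psi\geq0$ a smooth function on $E$ with compact
support. Let $\Phi$ be a smooth real function on an open neighborhood $W$ of $\supp\psi$. The
{\em lens} of $\Phi$ is the locally closed set
\[L:=\{-\psi<\Phi\leq\psi\}\subset\supp\psi\:.\]
We call $\Phi$ {\em non-characteristic} if neither $\Phi+\psi$ nor $\Phi-\psi$ has a critical point
with value $0$ in $\supp\psi$.
\end{defi}

\begin{lem} \label{lem:lens}
Let $Y$ be a manifold, and $\Phi$ a smooth function on $W\times Y$ such that $\Phi(\cdot,y)$ is
non-characteristic for all $y\in Y$. Let $\mathcal{L}\subset E\times Y$ be the union of the lenses
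$L_{y}$, and $\pi:E\times Y\to Y$ the projection. Then the cohomology sheaves of
$R\pi_{!}\Z_{\mathcal{L}}$ are locally constant, with stalks $H^{*}_{c}(L_{y})$.
\end{lem}

\begin{proof}
The sheaf $\Z_{\mathcal{L}}$ is supported in $\supp\psi\times Y$, which is proper over $Y$. On
$W\times Y$ there is an exact sequence
\[0\to\Z_{\{\Phi-\psi>0\}}\to\Z_{\{\Phi+\psi>0\}}\to\Z_{\mathcal{L}}\to0\:.\]
By \cite[prop.5.1.3, prop.5.3.3]{KS}, every non-zero covector in the micro-support of
$\Z_{\mathcal{L}}$ is therefore a multiple of $d(\Phi\pm\psi)$ at a zero of $\Phi\pm\psi$ in
$\supp\psi\times Y$. By assumption, such a covector is not a pullback from $Y$. So the estimate for
proper direct images \cite[prop.5.4.4]{KS} shows that the micro-support of $R\pi_{!}\Z_{\mathcal{L}}$
lies in the zero-section. This means that its cohomology sheaves are locally constant
(\cite[prop.5.4.5]{KS}). The stalks are given by base change.
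\end{proof}

Being non-characteristic is an open condition on $y$. So the lemma also applies over a compact
interval, if the family is defined on a neighborhood of it.

We apply this to the following data, which depend on a large integer $\lambda$. Put $N:=\lambda^{2}$,
and consider the spaces of loops
\[E:=\Bigl\{\gamma=\sum_{|k|\leq N}\gamma_{k}s^{k}\Bigm|\gamma_{k}\in\C^{n}\Bigr\}\;\supset\;
E_{+}:=\{\gamma\mid\gamma_{k}=0\text{ for }k\leq0\}\:.\]
Fix a smooth non-increasing function $\psi_{0}:\R\to[0,1]$, which is $1$ on $(-\infty,1]$ and $0$ on
$[2,\infty)$. We set
\[\rho(\gamma):=\sum_{k}|k-a|\,|\gamma_{k}|^{2}\:,\qquad\eta:=(\log\lambda)^{-2}\:,\qquad
\delta:=(\log\lambda)^{-3}\:,\qquad\psi:=\delta\cdot\psi_{0}(\rho/\eta)\:.\]
On $\supp\psi$ the Cauchy--Schwarz inequality gives
\begin{equation} \label{eq:sup}
\sup|\gamma|^{2}\leq\rho(\gamma)\sum_{|k|\leq N}\frac{1}{|k-a|}\leq\frac{C}{\log\lambda}\:.
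\end{equation}
So for large $\lambda$ the {\em action functional}
\[\Phi_{f}(\gamma):=\re\oint g-\frac{1}{2}\sum_{k}(k-a)|\gamma_{k}|^{2}\]
is defined near $\supp\psi$. We denote its lens by $L_{f}$.

A critical point $\gamma\in\supp\psi$ of $\Phi_{f}\pm\psi$ satisfies
\begin{equation} \label{eq:crit}
w_{k}=\sigma_{k}\gamma_{k}\quad(|k|\leq N)\:,\qquad\text{with}\quad\sigma_{k}:=k-a+\varepsilon\,|k-a|\:.
\end{equation}
Here $\varepsilon=\mp2\,d\psi/d\rho$ is real, and $|\varepsilon|\leq C/\log\lambda$. We always take
$\lambda$ so large that $|\varepsilon|\leq1/2$. Then $\|\gamma\|+\|D\gamma\|\leq C\|w\|$, and integrating
(\ref{eq:chain}) we get
\begin{equation} \label{eq:virial}
m\oint g=\sum_{k}k\,\sigma_{k}|\gamma_{k}|^{2}\geq\frac{1}{4}\|D\gamma\|^{2}\:.
\end{equation}
In particular
\begin{equation} \label{eq:size}
\rho(\gamma)+|\Phi_{f}(\gamma)|\leq C\|w\|^{2}\:.
\end{equation}
Moreover $\|Dw\|\leq m\|w\|+C\lambda\|D\gamma\|\leq C\lambda\|w\|$. So the part of $w$ with $|k|>N$ has
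norm at most $C\|w\|/\lambda$, and (\ref{eq:crit}) implies
\begin{equation} \label{eq:approx}
\|(D-a)\gamma-w\|\leq\frac{C}{\log\lambda}\,\|w\|\:.
\end{equation}
The constants in (\ref{eq:sup})--(\ref{eq:approx}) depend only on $m$, $a$, $\psi_{0}$ and a bound for
the second derivatives of $f$ on a fixed ball.

\begin{rem} \label{rem:small}
We will use the following criterion. Suppose that all critical points of $\Phi\pm\psi$ in $\supp\psi$
satisfy $\rho+|\Phi|\leq C\lambda^{-q}$, with $C,q>0$ independent of $\lambda$. For large $\lambda$ one
then has $\rho<\eta$ and $|\Phi|<\delta=\psi$ at these points. So $\Phi$ is non-characteristic.
\end{rem}

A loop $\gamma\in E_{+}$ is the boundary of a holomorphic disc centered at the origin. Since $f$ has
multiplicity $\geq m$, this gives $\oint g=\lambda P(\gamma_{1})$, i.e.
\begin{equation} \label{eq:plus}
\Phi_{f}(\gamma)=\lambda\re P(\gamma_{1})-\rho(\gamma)/2\qquad\text{for }\gamma\in E_{+}\:.
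\end{equation}
We use this formula to extend $\Phi_{f}$ to all of $E_{+}$. Consider the closed cone
\[K:=\{\gamma\in E_{+}\mid\re P(\gamma_{1})\leq0\}\:.\]
On $K$ one has $\Phi_{f}\leq0\leq\psi$. So $L_{f}\cap K=K\cap\{\Phi_{f}+\psi>0\}$ is closed in $L_{f}$
and open in $K$. We get morphisms
\begin{equation} \label{eq:res}
\Z_{L_{f}}\to\Z_{L_{f}\cap K}\to\Z_{K}\:.
\end{equation}
The main result of this section is:

\begin{thm} \label{thm:res}
For all sufficiently large $\lambda$, the morphisms (\ref{eq:res}) induce an isomorphism
$H^{*}_{c}(L_{f})\simeq H^{*}_{c}(K)$.
\end{thm}

\begin{proof}
We deform $\Phi_{f}$ through non-characteristic functions, all of which are given by (\ref{eq:plus}) on
$E_{+}$. The morphisms (\ref{eq:res}) are then defined in the family. By lemma~\ref{lem:lens}, they
induce morphisms of locally constant sheaves on the parameter interval. So it suffices to prove the
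claim at the end of the deformation.

1.) For $0<v\leq1$ put $f^{v}(x):=v^{-m}f(vx)$. This family extends analytically to $v=0$, with
$f^{0}=P$. So the estimates (\ref{eq:sup})--(\ref{eq:approx}) hold for $f^{v}$, uniformly in $v$.

Let $v>0$, and let $\gamma\in\supp\psi$ be a critical point of $\Phi_{f^{v}}\pm\psi$, with
$w=\lambda s^{m}\nabla f^{v}(\gamma)$. Then
\[v\,w=\lambda v^{2-m}\,s^{m}\nabla f(v\gamma)\:.\]
By (\ref{eq:sup}) and (\ref{eq:approx}), theorem~\ref{thm:loops} applies for large $\lambda$ to the
germ $f$, the loop $v\gamma$ and the number $\lambda v^{2-m}$. It gives $w=0$ or
$\lambda\|w\|^{m-2}\leq C$, with $C$ independent of $v$. For $m=2$ and large $\lambda$ this forces
$w=0$, and for $m\geq3$ it gives $\|w\|\leq C\lambda^{-1/(m-2)}$. By (\ref{eq:size}) and
remark~\ref{rem:small}, all $\Phi_{f^{v}}$ with $v>0$ are non-characteristic.

2.) Next we decouple the variable $\gamma_{1}$. For $0\leq v\leq1$ put $\tau_{1}:=1$, $\tau_{k}:=v$ for
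$k\neq1$, and $u:=\sum\tau_{k}\gamma_{k}s^{k}$. Consider
\[\Psi_{v}(\gamma):=\re\oint\lambda s^{-m}P(u)-\frac{1}{2}\sum_{k}(k-a)|\gamma_{k}|^{2}\:,\]
so that $\Psi_{1}=\Phi_{f^{0}}$. A critical point of $\Psi_{v}\pm\psi$ satisfies
$\tau_{k}w_{k}=\sigma_{k}\gamma_{k}$ for $|k|\leq N$, where now $w=\lambda s^{m}\nabla P(u)$. By Euler's
identity for $P$, and by (\ref{eq:chain}) for $P$ and $u$,
\[0=\oint\langle Du-u,w\rangle=\sum_{k}(k-1)\,\sigma_{k}|\gamma_{k}|^{2}\:.\]
Since $(k-1)\sigma_{k}>0$ for $k\neq1$, we get $\gamma=\gamma_{1}s$ and
$\sigma_{1}\gamma_{1}=\lambda\nabla P(\gamma_{1})$.

The function $\re P$ has only finitely many critical values on the unit sphere of $\C^{n}$. Choose
$c_{0}>0$ such that none of them lies in $(0,2c_{0})$. If $\gamma_{1}\neq0$, then
$y:=\gamma_{1}/|\gamma_{1}|$ is a critical point on the sphere, and
\[m\,\lambda\,|\gamma_{1}|^{m-2}\re P(y)=\sigma_{1}>0\:.\]
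So $\re P(y)\geq2c_{0}$ and $\lambda|\gamma_{1}|^{m-2}\leq C$. Moreover
$\rho+|\Psi_{v}|\leq C|\gamma_{1}|^{2}$ at $\gamma$. As in 1.) we conclude that all $\Psi_{v}$ are
non-characteristic for large $\lambda$. This includes the case $v=0$ of the first deformation.

3.) It remains to prove the claim for the lens $L$ of
\[\Psi_{0}=\lambda\re P(\gamma_{1})+\tfrac{1}{2}(\rho_{-}-\rho_{1}-\rho_{+})\:.\]
Here $\rho_{-},\rho_{1},\rho_{+}$ are the parts of $\rho$ with $k\leq0$, $k=1$ and $k\geq2$. Call a space
{\em acyclic} if its cohomology with compact support vanishes. We have to show that $K\setminus L$ and
$L\setminus K$ are acyclic. We use the following facts:
\begin{itemize}
\item The empty set is acyclic, and so is any product with a half-open interval.
\item A space is acyclic if it admits a map with acyclic fibres.
\item A space is acyclic if an open subset and its complement are acyclic.
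\end{itemize}
Recall also that $|d\psi/d\rho|\leq1/4$.

Along each ray of the cone $K$, the function $\Psi_{0}+\psi$ decreases strictly from $\delta$ to
$-\infty$. So $K\setminus L$ meets each ray in a closed half-line not containing $0$. Hence it is
acyclic.

The functions $\Psi_{0}\pm\psi$ increase strictly to $+\infty$ with $\rho_{-}$. So each non-empty fibre
of the projection $L\setminus E_{+}\to E_{+}$ has the form $\{\alpha<\rho_{-}\leq\alpha'\}$, with
$\alpha\geq0$. Hence $L\setminus E_{+}$ is acyclic.

The functions $\Psi_{0}\pm\psi$ decrease strictly to $-\infty$ with $\rho_{+}$. Project
$(L\cap E_{+})\setminus K$ to the coordinate $z=\gamma_{1}$, and put
$H_{\pm}(z):=(\Psi_{0}\pm\psi)(z\,s)$. Over $\{H_{+}\leq0\}$ the fibres are empty. Over $\{H_{-}>0\}$
they are empty or of the form $\{\alpha\leq\rho_{+}<\alpha'\}$ with $\alpha>0$, hence acyclic. Over
\[L_{0}:=\{z\in\C^{n}\mid\re P(z)>0\:,\;H_{-}(z)\leq0<H_{+}(z)\}\]
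they are open balls, whose radius depends continuously on $z$. So we only have to show that $L_{0}$ is
acyclic.

4.) Write $z=r\,y$, with $|y|=1$, $r>0$ and $p:=\re P(y)>0$. Then
\[H_{\pm}=\lambda\,p\,r^{m}-(1-a)\,r^{2}/2\pm\psi\:,\]
where $\psi$ depends only on $r$.

Consider first $L_{0}\cap\{p\leq c_{0}\}$, and fix $r$. The remaining conditions are either never
satisfied, or they say that $p$ lies in an interval $(\alpha,\alpha']\subset(0,c_{0}]$. Over
$(0,2c_{0})$ the function $\re P$ on the unit sphere is a trivial fibration. So the fibres of $r$ are
acyclic.

Now consider $L_{0}\cap\{p>c_{0}\}$, and fix $y$. For $m\geq3$ put $r_{0}:=(\lambda p)^{-1/(m-2)}$. For
$m=2$ put $r_{0}:=0$ and assume $\lambda c_{0}\geq1$. For $r\leq r_{0}$ and large $\lambda$ one has
$|\Psi_{0}|\leq r_{0}^{2}<\delta=\psi$, so that $H_{-}<0<H_{+}$. For $r>r_{0}$ one has
$\lambda p\,r^{m-2}\geq1$, and therefore
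\[\partial H_{\pm}/\partial r\geq m\,r-r-r/2\geq r/2\:.\]
So the fibre over $y$ is a half-open interval $(0,r_{1}]$. Hence both parts of $L_{0}$ are acyclic.
\end{proof}


\section{Specialization}

In this section $f_{t}(x)=f(x,t)$ is a family as in theorem~\ref{thm:main}. The constancy of the Milnor
number is used only through the following two inequalities.

\begin{lem} \label{lem:loj}
There are $C>0$ and $0<\kappa<1$ such that for all $(x,t)$ near $(0,0)$:
\begin{equation} \label{eq:loj}
|f_{t}(x)|\leq C\,|\nabla f_{t}(x)|^{1+\kappa}\quad\text{and}\quad|x|\leq C\,|\nabla f_{t}(x)|^{\kappa}\:.
\end{equation}
\end{lem}

\begin{proof}
The \L ojasiewicz gradient inequality for the function $f$ of all variables $(x,t)$ gives
$|f|\leq C(|\nabla f_{t}|+|\partial f/\partial t|)^{1+\kappa}$ for some $\kappa>0$ (\cite[sec.6]{BM}).
In a $\mu$-constant family one has $|\partial f/\partial t|\leq C|\nabla f_{t}|$ near $(0,0)$, by the
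theorem of L\^e--Saito and Teissier (\cite{LS}, see also \cite[thm.1.1]{Gr}). This proves the first
inequality.

By conservation of the total Milnor number, the zero set of $\nabla f_{t}(x)$ near $(0,0)$ is
$\{x=0\}$. So the second inequality follows from the analytic Nullstellensatz. Both inequalities remain
true if $\kappa$ is made smaller.
\end{proof}

Let $\Delta$ be a small open disc around $0$, over which (\ref{eq:loj}) holds on a fixed ball in
$\C^{n}$. Let $m\geq2$ be the smallest multiplicity of the germs $f_{t}$, $t\in\Delta$. For the moment
$P_{t}$ denotes the homogeneous part of degree $m$ of $f_{t}$. It is non-zero outside a discrete set of
parameters. All projections to $\Delta$ are denoted by $\pi$.

\begin{thm} \label{thm:constant}
The complex
\[\mathcal{G}:=R\pi_{!}\,\Z_{\{(z,t)\in\C^{n}\times\Delta\,\mid\,\re P_{t}(z)\leq0\}}\]
has locally constant cohomology sheaves near $t=0$.
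\end{thm}

\begin{proof}
1.) Define $a$ by (\ref{eq:a}), with $\kappa$ as in lemma~\ref{lem:loj}. Then the results of the first
section apply to each $f_{t}$, with the same $m$ and $a$. We claim that there is a $\lambda_{0}$ such
that $\Phi_{f_{t}}$ is non-characteristic for {\em all} $t\in\Delta$ and $\lambda\geq\lambda_{0}$.

Let $\gamma\in\supp\psi$ be a critical point of $\Phi_{f_{t}}\pm\psi$. In this step all constants are
independent of $t$. By (\ref{eq:approx}) we have for large $\lambda$
\begin{equation} \label{eq:w}
\|w\|\leq2\,\|D\gamma\|+2\sup|\gamma|\:,
\end{equation}
and $\sup|\gamma|\leq1$ by (\ref{eq:sup}). The first inequality in (\ref{eq:loj}) says
$|g|\leq C\lambda^{-\kappa}|w|^{1+\kappa}$. Together with (\ref{eq:virial}) this gives
\[\|D\gamma\|^{2}\leq C\lambda^{-\kappa}\|w\|^{1+\kappa}\leq C\lambda^{-\kappa}(1+\|D\gamma\|)^{2}\:.\]
For large $\lambda$ it follows that $\|D\gamma\|\leq C\lambda^{-\kappa/2}$ and $\|w\|\leq C$.

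So the loop contains a point $x$ with $|\nabla f_{t}(x)|\leq C/\lambda$. By the second inequality in
(\ref{eq:loj}), this point satisfies $|x|\leq C\lambda^{-\kappa}$. The length of the loop is at most
$2\pi\|D\gamma\|$, so $\sup|\gamma|\leq C\lambda^{-\kappa/2}$. Now (\ref{eq:w}) gives
$\|w\|\leq C\lambda^{-\kappa/2}$, and the claim follows from (\ref{eq:size}) and remark~\ref{rem:small}.

2.) The set $\{\re P_{t}(z)\leq0\}$ is subanalytic in $\PP^{n}\times\Delta$, so $\mathcal{G}$ is
$\R$-constructible. Hence there is an open disc $\Delta'\subset\Delta$ around $0$ such that
$R\Gamma(\Delta',\mathcal{G})\to\mathcal{G}_{0}$ is an isomorphism
(\cite[prop.8.4.8, lem.8.4.7]{KS}). It suffices to show that
$R\Gamma(\Delta',\mathcal{G})\to\mathcal{G}_{t_{1}}$ is an isomorphism for every $t_{1}\in\Delta'$,
since $\mathcal{G}|\Delta'$ is then isomorphic to a constant complex.

3.) Fix $t_{1}\in\Delta'$. Choose $\lambda\geq\lambda_{0}$ so large that theorem~\ref{thm:res} holds for
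the two germs $f_{0}$ and $f_{t_{1}}$. Let $\mathcal{L}\subset E\times\Delta$ be the union of the lenses
$L_{f_{t}}$, and
\[\mathcal{K}:=\{(\gamma,t)\in E_{+}\times\Delta\mid\re P_{t}(\gamma_{1})\leq0\}\:.\]
By (\ref{eq:plus}), the set $\mathcal{L}\cap\mathcal{K}$ is closed in $\mathcal{L}$ and open in
$\mathcal{K}$. The coefficients $\gamma_{2},\dots,\gamma_{N}$ are free on $\mathcal{K}$. So with
$d:=2n(N-1)$ we get a morphism
\[\mathcal{M}:=R\pi_{!}\Z_{\mathcal{L}}\to R\pi_{!}\Z_{\mathcal{K}}\simeq\mathcal{G}[-d]\:,\]
whose stalks are induced by (\ref{eq:res}). For $t\in\Delta'$ it gives a commutative diagram
\[\begin{CD}
R\Gamma(\Delta',\mathcal{M}) @>>> R\Gamma(\Delta',\mathcal{G})[-d]\\
@VVV @VVV\\
\mathcal{M}_{t} @>>> \mathcal{G}_{t}[-d]\:.
\end{CD}\]
The left arrow is an isomorphism for all $t$, by 1.) and lemma~\ref{lem:lens}. The lower arrow is an
isomorphism for $t=0$ and $t=t_{1}$, by the choice of $\lambda$. For $t=0$ the right arrow is an
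isomorphism by 2.), hence so is the upper arrow. Therefore the right arrow is also an isomorphism for
$t=t_{1}$.
\end{proof}

\begin{rem}
The radius $r$ in theorem~\ref{thm:loops} is not claimed to be uniform in $t$. This is why $\lambda$ is
chosen after $t_{1}$. The complex $\mathcal{G}$ and the disc $\Delta'$ do not depend on $\lambda$.
\end{rem}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of theorem~\ref{thm:main}]
1.) We shrink $\Delta$ so that theorem~\ref{thm:constant} holds on all of it. By the distinguished
triangle
\[R\pi_{!}\Z_{\{\re P_{t}>0\}}\to\Z_{\Delta}[-2n]\to\mathcal{G}\xrightarrow{[1]}\:,\]
the first complex has locally constant cohomology sheaves. Its stalk $H^{2n}_{c}(\{\re P_{t}>0\})$ is
non-zero if and only if $P_{t}\neq0$. So $P_{t}\neq0$ for all $t\in\Delta$. Thus all $f_{t}$ have
multiplicity $\nu=m$, and $P_{t}$ is the initial form.

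2.) Let $\mathcal{F}:=\{(z,t)\mid P_{t}(z)=1\}$. The map $(z,t,u)\mapsto(u^{1/\nu}z,t)$ is a
homeomorphism
\[\mathcal{F}\times\{u\in\C\mid\re u>0\}\simeq\{\re P_{t}>0\}\]
over $\Delta$. So $R\pi_{!}\Z_{\mathcal{F}}$ has locally constant cohomology sheaves. The open subset
$\mathcal{F}':=\mathcal{F}\cap(\Omega\times\Delta)$ is, for small $\Delta$, trivialized by the maps
$j_{t}$. So
\[R\pi_{!}\Z_{\mathcal{F}'}\to R\pi_{!}\Z_{\mathcal{F}}\]
is a morphism between complexes with locally constant cohomology sheaves. By Poincar\'e duality, its
stalk at $t$ is the map $H_{*}(F_{t}\cap\Omega)\to H_{*}(F_{t})$ induced by the inclusion. This is an
isomorphism for $t=0$, hence for all $t$. This proves (b).

3.) The group of $\nu$-th roots of unity acts freely on $F_{t}\cap\Omega\subset F_{t}$, with quotients
$\PP(\Omega)\subset\PP^{n-1}\setminus X_{t}$. By 2.) and the spectral sequences of these two coverings,
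the last inclusion is a homology isomorphism. By Poincar\'e duality,
\[H^{*}_{c}(\PP^{n-1}\setminus T)\to H^{*}_{c}(\PP^{n-1}\setminus X_{t})\]
is an isomorphism. The five lemma for the pairs $(\PP^{n-1},T)$ and $(\PP^{n-1},X_{t})$ shows that the
restriction $H^{*}(T)\to H^{*}(X_{t})$ is an isomorphism. So $sp^{*}:H^{*}(X_{0})\to H^{*}(X_{t})$ is an
isomorphism of rings.

4.) For $n\geq4$ every hypersurface in $\PP^{n-1}$, singular or not, is simply connected by the
Lefschetz theorem (\cite[thm.7.4]{Mi1}). Since $X_{t}$ and $X_{0}$ are compact polyhedra, $sp$ is a
homotopy equivalence by Whitehead's theorem. For $n=2$ it is a bijection of finite sets.

For $n=3$ both spaces are connected projective curves. Such a curve is homotopy equivalent to the wedge
of its normalized components, of genera $g_{1},\dots,g_{l}$ say, and of some circles. These data are
determined by the cohomology ring. Indeed $l=b_{2}$. Evaluating the cup product on a class
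$(\varphi_{1},\dots,\varphi_{l})\in H_{2}\otimes\mathbb{Q}$ gives an alternating form on $H^{1}$ of rank
$\sum_{\varphi_{i}\neq0}2g_{i}$. So the positive genera correspond to the hyperplanes on which this rank
drops, and the generic drop on such a hyperplane is $2g_{i}$. The number of circles is
$b_{1}-\sum2g_{i}$. Hence $X_{t}$ and $X_{0}$ are homotopy equivalent in this case too.
\end{proof}

\begin{proof}[Proof of corollary~\ref{cor:global}]
A germ with Milnor number $\mu$ is $(\mu+1)$-determined. So truncating $f_{t}$ at degree $\mu+1$ changes
neither its Milnor number nor its initial form. The polynomials of degree $\leq\mu+1$ which vanish at $0$
and have Milnor number $\mu$ there form a locally closed algebraic set. Any two points in one of its
connected components are joined by a finite chain of holomorphic discs. On each disc the homotopy type
of the projectivized tangent cone is locally constant, by theorem~\ref{thm:main}. Finally, the number of
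irreducible components is the rank of $H^{2n-4}(X_{t})$.
\end{proof}

\begin{proof}[Proof of corollary~\ref{cor:milnor}]
By theorem~\ref{thm:main}(b), the map $j_{t}$ induces a bijection of connected components, and a
homology isomorphism on each of them. The suspension of a connected space is simply connected. So
Whitehead's theorem, applied to each component, gives the first claim.

Now suppose that the critical locus of $P_{0}$ has codimension $\geq3$. Then the same holds for $P_{t}$
with $t$ small. For $n=3$ the curves $X_{t}$ are smooth, and the claim follows from Ehresmann's theorem.
So let $n\geq4$. The Milnor fibre of a function of $n$ variables whose critical locus has dimension $k$
is $(n-k-2)$-connected (\cite{KM}). Hence $F_{0}$ and $F_{t}$ are simply connected.

Put $M:=F_{t}\cap\overline{\Omega}$ and $M':=F_{t}\cap\{|z|\leq R\}$, with $R$ large. The formula for
$j_{t}$ identifies $M$ with $F_{0}\cap\{|z|\leq c^{-1/\nu}\}$. So $M$ and $M'$ are compact manifolds with
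boundary, of real dimension $2n-2$, whose interiors are diffeomorphic to $F_{0}$ and $F_{t}$. Both have
handle decompositions with handles of index $\leq n-1$ (\cite[sec.7]{Mi1}). Dually, they are obtained from
their boundaries by attaching handles of index $\geq n-1\geq3$. So $\partial M$ and $\partial M'$ are
simply connected.

By van Kampen's theorem, the cobordism $V:=M'\setminus\operatorname{int}M$ is simply connected as well.
Moreover $H_{*}(V,\partial M)=H_{*}(M',M)=0$ by theorem~\ref{thm:main}(b). Since $\dim V\geq6$, the
$h$-cobordism theorem \cite[thm.9.1]{Mi2} shows that $V$ is a product. Therefore $M'$ is diffeomorphic
to $M$, and $F_{t}$ to $F_{0}$.
\end{proof}


\end{document}
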